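\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\A}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\fo}{\mathfrak{o}}\newcommand{\fc}{\mathfrak{c}}\newcommand{\fs}{\mathfrak{s}}
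\newcommand{\fm}{\mathfrak{m}}\newcommand{\one}{\mathbf{1}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\disc}{disc}

\title{A power saving for counting $A_4$-quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of quartic fields with Galois group $A_4$ and discriminant at most $X$ is $c_1X^{1/2}\log X+c_0X^{1/2}+O(X^{1/2-\delta})$ for some $\delta>0$. This is Malle's conjecture for $A_4$, with a secondary term and a power-saving error term.
\end{abstract}

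\maketitle
\tableofcontents

\section{Introduction}

Malle's conjecture \cite{Mal04} attaches to each transitive group $G\subseteq S_n$ a growth rate for the number fields of degree $n$ with Galois group $G$, ordered by discriminant. In degree four it is a theorem for the abelian groups, for $D_4$ and for $S_4$ \cite{Wri89,CDO02,Bha05}. The remaining group is $A_4$. Let $N(X)$ be the number of isomorphism classes of $A_4$-quartic fields $L$ with $\Delta_L\le X$. The prediction is that $N(X)$ is asymptotic to a multiple of $X^{1/2}\log X$. We prove this with a secondary term and a power saving.

\begin{theorem}\label{thm:main}
There exists $\delta>0$ such that
\[N(X)=c_1X^{1/2}\log X+c_0X^{1/2}+O(X^{1/2-\delta}),\]
where $c_0$ is given by \eqref{eq:c0} and
\[c_1=\frac{35}{1296}\prod_{p>3}\Big(1-\frac1p\Big)^2\Big(1+\frac{2+(\frac{-3}{p})}{p}\Big).\]
\end{theorem}

Baily \cite{Bai80} showed that $N(X)\gg X^{1/2}$, and Loughran and Paterson \cite{LP25} improved this to $N(X)\gg X^{1/2}\log X$. The upper bound $N(X)\ll X^{0.779}$ is proved in \cite{BSTTTZ}. The leading constant was predicted by Cohen, Diaz y Diaz and Olivier \cite{CDO06}, and in the above form by Loughran and Santens \cite[Conj.~1.1]{LS24}. The title of the recent preprint \cite{Xia26} announces an asymptotic formula. We have not had access to that work, and we claim no priority for the leading term. We know of no earlier result giving the secondary term or a power saving. We do not compute $\delta$, and the value which our proof yields is very small.

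If the cubic resolvent of $L$ has conductor $f$, then $\Delta_L=(fn)^2$ for an integer $n$, which records the inertia groups of even order. The method of \cite{LP25} treats the range where $f$ is a small power of $X$. For Theorem \ref{thm:main} we need every range, and the hardest is the opposite one, where $n$ is bounded. Most of the paper is devoted to the following count in that range, which is uniform in the local conditions.

We consider continuous homomorphisms $\rho:\Gamma_k\to A_4$ from the absolute Galois group of a field $k$, up to conjugacy, and write $\Aut\rho$ for the centraliser of the image. Through the inclusion $A_4\subset\SO_3$, such a $\rho$ twists Hamilton's quaternions into a quaternion algebra $\cD_\rho$ over $k$. For $k$ local, put $\epsilon(\rho)=1$ if $\cD_\rho$ is split and $\epsilon(\rho)=-1$ otherwise. Let $S$ be a finite set of primes containing $2$ and $3$, and put $q=\prod_{p\in S}p$. Let $\cF_S$ be the set of surjective $\rho:\Gamma_\Q\to A_4$ for which no prime outside $S$ has inertia of order $2$. Let $f_S(\rho)$ be the product of the ramified primes outside $S$.

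\begin{theorem}\label{thm:key}
There are absolute constants $C,\delta>0$ with the following property. Fix $\rho_\nu:\Gamma_{\Q_\nu}\to A_4$ for each $\nu\in S\cup\{\infty\}$. Then for $T\ge1$, the number of $\rho\in\cF_S$ with these localisations and with $f_S(\rho)\le T$ is
\[\frac{1+\prod_\nu\epsilon(\rho_\nu)}{\prod_\nu|\Aut\rho_\nu|}\,\fc_ST+O(q^CT^{1-\delta}).\]
Here $\fc_S$ is the residue at $s=1$ of $\prod_{p\notin S,\,p\equiv1\bmod3}(1+2p^{-s})$, and the implied constant is absolute.
\end{theorem}

A special case is Malle's prediction \cite{Mal08} for $2$-torsion in class groups of cyclic cubic fields, with a power saving.

\begin{corollary}\label{cor:cl}
There exists $\delta>0$ such that the mean of $\#\Cl_F[2]$ over the cyclic cubic fields $F$ with $\Delta_F\le X$ is $3/2+O(X^{-\delta})$.
\end{corollary}

To prove Theorem \ref{thm:key} we count pairs $(\rho,v)$, where $v$ is a vector in a lattice of rank $3$ attached to $\rho$. We show that such pairs are orbits of a form of $\SO_3$ on the minimal nilpotent orbit of the exceptional group $G_2$. Once we fix the value of a certain quartic form in $v$, the count becomes the integral of a Siegel transform over closed orbits of $\SO(2,1)$ in $G_2(\R)/G_2(\Z)$. These orbits equidistribute at a polynomial rate, by a theorem of Einsiedler, Margulis and Venkatesh \cite{EMV}. The cusp and the necessary sieves are controlled by counting points on conics. Totally real fields lead to a compact $\SO_3$, so we recover them from the complex ones by duality.

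Several ideas are borrowed. Bounding $2$-torsion through small elements of square norm comes from \cite{BSTTTZ}, and the form $Q$ of \S\ref{sec:lat} is a version of Bhargava's resolvent map \cite{Bha04}. Finding a mass by counting auxiliary vectors in two ways is in the spirit of \cite{ERS}. Poisson summation on Galois cohomology is developed in \cite{AO21}, and our use of zero density estimates for large $n$ follows \cite{PTW}.

\subsection{Relation to stacks and the Brauer group}
The sign in Theorem \ref{thm:key} comes from a Brauer class on the stack $BA_4$. This class does not affect $c_1$, but it does contribute to $c_0$. Loughran and Santens predicted that it affects the leading constant when the fields are ordered by $fn^2$, and we confirm this.

\begin{theorem}\label{thm:LS}
Conjecture 1.2 of \cite{LS24} holds with a power saving. That is, with $Z_\pm$ as in \eqref{eq:Z}, the numbers of totally real and of complex $A_4$-quartic fields with $fn^2\le X$ are respectively
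\[\tfrac1{24}\big(Z_+(2)+Z_-(2)\big)X+O(X^{1-\delta}),\qquad\tfrac18\big(Z_+(2)-Z_-(2)\big)X+O(X^{1-\delta}).\]
\end{theorem}

\subsection{Overview of the paper}
In \S\ref{sec:lat} we attach lattices to $A_4$-quartics and prove the upper bounds that we need. In \S\ref{sec:G2} we pass to $G_2$ and prove the equidistribution statement. Theorem \ref{thm:key} and Corollary \ref{cor:cl} are proved in \S\ref{sec:key}, Theorem \ref{thm:main} in \S\ref{sec:count}, and Theorem \ref{thm:LS} in \S\ref{sec:stacks}.

\subsection{Notation and conventions}
The letters $C$ and $\eta$ denote positive absolute constants, large and small respectively, which may change from line to line. Implied constants depend at most on an arbitrary $\eps>0$. We put $\omega=e^{2\pi i/3}$, $E=\Q(\omega)$ and $\fo=\Z[\omega]$. Conjugation, the norm $\cN$ and the trace $\Tr$ of $E/\Q$ are extended to objects of the form $k\otimes E$, acting on the second factor. For $p>3$ we put $\kappa_p=1+(\frac{-3}p)$. Successive minima are written $\lambda_i$. The powerful part of an integer is the product of the $p^j$ with $j\ge2$ which exactly divide it. We write $V_4\subset A_4$ for the Klein group and $\psi$ for the cubic character induced by $\rho$.

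\section{Lattices attached to $A_4$-quartics}\label{sec:lat}

\subsection{Twists of the standard representation}
Regard $A_4$ as the group of signed cyclic permutation matrices in $\SO_3(\Z)$. For $k$ of characteristic zero and $\rho:\Gamma_k\to A_4$, put
\[U_\rho=\{v=(v_0,v_1,v_2)\in\bar k^3:\rho(\sigma)\sigma(v)=v\text{ for all }\sigma\in\Gamma_k\}.\]
This $k$-space inherits the dot product, the cross product and the determinant. We have $\cD_\rho=k\oplus U_\rho$, with $vv'=-\langle v,v'\rangle+v\times v'$. For $k$ local, the form $dv=dv_0\,dv_1\,dv_2$ gives a measure on $U_\rho$. For $k=\Q$ we use the norm $\|v\|^2=\sum|v_i|^2$. A lattice $\Lambda$ then has covolume $|\det\Lambda|$, where $\det\Lambda$ is the determinant of a basis.

Let $\Theta=\operatorname{diag}(1,\omega,\omega^2)$ act on $(\bar k\otimes E)^3$, and put
\[t(v)=\langle v,v\rangle,\qquad\tau(v,v')=\langle v,\Theta v'\rangle,\qquad\tau(v)=\tau(v,v).\]
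Then
\begin{equation}\label{eq:inv}
3v_i^2=t+\omega^{-i}\tau+\omega^i\bar\tau,\qquad27(v_0v_1v_2)^2=t^3-3t\tau\bar\tau+\tau^3+\bar\tau^3.
\end{equation}

Let $k$ be $\Q$ or $\Q_p$, and let $\Lambda_\rho\subset U_\rho$ be the lattice of vectors with integral coordinates. For $p\ge5$, diagonalising a generator of inertia shows that $\ord_p\det\Lambda_\rho$ is $1$ if $\rho$ is ramified at $p$, and $0$ otherwise. For $p=2,3$ it is bounded.

The Galois group acts on the values of $\tau$ on $U_\rho$ through a cubic character. Multiplying an invertible value by an element of $(k\otimes E)^\times$, we obtain $\theta$ such that $\theta^3\in k\otimes E$ is integral and cubefree. It is unique up to a unit. Put
\[Q=\tau/\theta,\qquad\alpha=\bar\theta^2/\theta,\qquad\text{so that}\qquad\theta\bar\theta=\cN\alpha,\qquad\theta^3=\bar\alpha\,\cN\alpha.\]
Both $\alpha$ and the values of $Q$ lie in $k\otimes E$. Since $\theta^3$ is cubefree, the bilinear form $Q$ is integral on $\Lambda_\rho$. For the same reason $\alpha$ is integral, and $\cN\alpha$ is squarefree and supported on primes $p\equiv1\bmod3$. By Kummer theory, a prime $p\ne3$ divides $\cN\alpha$ if and only if it ramifies in $\psi$. So for $\rho\in\cF_S$ we have
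\[f_S\le\cN\alpha\le qf_S,\qquad f_S\le|\det\Lambda_\rho|\ll qf_S.\]

For a lattice $\Lambda$ with dual $\Lambda^*$, the cross products form the lattice $\Lambda\times\Lambda=(\det\Lambda)\Lambda^*$. For $w=v\times v'$ we have
\begin{equation}\label{eq:cross}
\begin{aligned}
\beta&:=\bar\tau(w)/\theta^2=Q(v)Q(v')-Q(v,v')^2,\\
m&:=t(w)/\theta\bar\theta=2\cN Q(v,v')-\Tr\big(Q(v)\overline{Q(v')}\big).
\end{aligned}
\end{equation}
In particular $m$ and $\beta$ are integral on $\Lambda_\rho\times\Lambda_\rho$. For $k=\Q$ we have $|m|,|\beta|\le\|w\|^2/\cN\alpha$.

\subsection{Upper bounds}
We use a result of Browning and Heath-Brown \cite[Thm.~6]{BHB}. Suppose that an integral ternary quadratic form has determinant $\Delta\neq0$, and let $\Delta_0$ be the gcd of its $2\times2$ minors. Then the number of its primitive zeros with $|x_i|\le B_i$, where $B_i\geq1$, is
\begin{equation}\label{eq:BHB}
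\ll|\Delta|^\eps\big(1+(B_1B_2B_3\Delta_0^{3/2}/|\Delta|)^{1/3}\big).
\end{equation}

\begin{lemma}\label{lem:conic}
Let $Y,Z\ge1$ and let $\mathscr Q\subset\Z\times\fo$ be a set of pairs with $|m|,|\beta|\le Y$. The number of $\rho\in\cF_S$ with $|\alpha|\le Z$, for which some non-zero $w\in\Lambda_\rho\times\Lambda_\rho$ has $(m,\beta)\in\mathscr Q$, is
\[\ll(qYZ)^\eps\big(|\mathscr Q|+Z|\mathscr Q|^{1/4}Y^{3/4}+Z^{1/2}Y^{7/4}+Z^{3/2}Y^{1/4}\big).\]
\end{lemma}
\begin{proof}
As $\rho$ is surjective, the $w_i$ are non-zero and generate the field cut out by $\rho$. So $(\alpha,m,\beta)$ determines $\rho$ up to $O(1)$ choices, by \eqref{eq:inv}. Moreover $z=3w_0w_1w_2/\cN\alpha$ satisfies
\begin{equation}\label{eq:conic}
3z^2=(m^3-3m\cN\beta)\cN\alpha+\Tr(\beta^3\bar\alpha^2).
\end{equation}
Thus $z$ is a non-zero integer, and $(\alpha,z)$ is a primitive zero of a ternary form. Its determinant is a constant multiple of $D_1^2D_2$, where $D_1=m^2-\cN\beta$ and $D_2=m^2-4\cN\beta$. The number $D_2$ is a non-zero multiple of $\prod(w_0\pm w_1\pm w_2)$. Galois permutes these four factors transitively up to sign, so $D_2\ne0$.

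Suppose that $D_1\ne0$. Let $c$ be the largest integer dividing $m$ and $\beta$, and put $y=\max(|m|,|\beta|)$. The content of the binary form in \eqref{eq:conic} divides $3(m^3-3m\cN\beta)$ and $9\beta^3$, so $\Delta_0\ll c^3$. By \eqref{eq:BHB} the number of $\alpha$ is
\[\ll Y^\eps(1+Zg(m,\beta)),\qquad g=y^{1/2}c^{3/2}|D_1^2D_2|^{-1/3}.\]
The function $g$ is invariant under scaling. Since $\max|D_i|\gg y^2$, for $c=1$ we have $g^{4/3}\ll y^{-2/9}\min|D_i|^{-8/9}$. Given $m$ and $D_i$ there are $O(Y^\eps)$ choices of $\beta$. So the sum of $g^{4/3}$ over the pairs with $c=1$ and $y\le Y'$ is $O(Y'Y^\eps)$, and its sum over all pairs is $O(Y^{1+\eps})$. H\"older's inequality now gives the first two terms.

Suppose that $D_1=0$. By Hilbert 90 we have $m=c\,\cN\gamma$ and $\beta=c\gamma^2$, where now $c\in\Q^\times$, and $\gamma\in\fo$ has no rational prime factor. Here $\cN\gamma\le3Y$. Equation \eqref{eq:conic} reads $z^2=-c^3j^2$, where
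\[j=(\gamma^3\bar\alpha-\bar\gamma^3\alpha)/\sqrt{-3}\in\Z.\]
So $-c$ is a square, and $(\alpha,\gamma)$ determines $\rho$ up to $O(1)$ choices. Put $d_i=\omega^{2i}\gamma\theta-\omega^{-2i}\bar\gamma\bar\theta$. Then $d_0d_1d_2=\sqrt{-3}\,j\,\cN\alpha$ and $3w_i^2=c\,d_0d_1d_2/d_i$. Let $p\mid j$ and $p\nmid q\,\cN\gamma$. Then $p\nmid\cN\alpha$, so $\rho$ is unramified at $p$. At a place above $p$, exactly one $d_i$ is a non-unit. Hence some $w_i^2$ has valuation $\ord_p(cj)$, and $\ord_pj$ is even. This leaves $O((qY)^\eps Z^{1/2}|\gamma|^{3/2})$ values of $j$, and each gives $O(1+Z|\gamma|^{-3})$ values of $\alpha$. Summing over $\gamma$ gives the last two terms.
\end{proof}

Let $\cF_S(T)$ consist of the $\rho\in\cF_S$ with $T/2\le f_S\le2T$. For such $\rho$ define the \emph{skewness} $\sk(\rho)=T^{2/3}/\min\|w\|$, where $w$ runs over the non-zero vectors in $\Lambda_\rho\times\Lambda_\rho$. This minimum is $\asymp\lambda_1\lambda_2$. So Minkowski's theorem gives $\sk(\rho)\gg q^{-1}$ and, for $B\gg T^{1/3}$,
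\begin{equation}\label{eq:mink}
\lambda_3(\Lambda_\rho)\ll q\sk(\rho)T^{1/3},\qquad\#\{v\in\Lambda_\rho:\|v\|\le B\}\ll q(1+\sk(\rho)^2)B^3/T.
\end{equation}

\begin{proposition}\label{prop:upper}
Let $T\ge1$.
\begin{enumerate}
\item For $K\gg q^{-1}$, the number of $\rho\in\cF_S(T)$ with $\sk(\rho)\ge K$ is $O(q^CT^\eps(TK^{-3}+T^{5/6}))$. In particular $|\cF_S(T)|\ll q^CT^{1+\eps}$.
\item Let $K\ge q$ and $D\ge1$. Consider the pairs $(\rho,v)$ with $\rho\in\cF_S(T)$, $\sk(\rho)\le K$, $v\in\Lambda_\rho$ and $\|v\|\ll K^2T^{1/3}$. The number of them for which $\cN Q(v)$ is non-zero with powerful part greater than $D$ is $O(K^CT^\eps(TD^{-1/8}+T^{5/6}))$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), apply Lemma \ref{lem:conic} with $Z^2=2qT$, $Y=2T^{1/3}K^{-2}$ and all pairs $(m,\beta)$. There is nothing to count if $Y<1$.

For (2), choose $v'\in\Lambda_\rho$ independent of $v$ with $\|v'\|\le\lambda_3$. The elements $Q(v),Q(v,v'),Q(v')$ of $\fo$ are $O(K^CT^{1/6})$. The condition on $Q(v)$ leaves $O(K^CT^{1+\eps}D^{-1/2})$ possible triples. Apply Lemma \ref{lem:conic} to the set of pairs which these give in \eqref{eq:cross}. Each $\rho$ has $O(K^C)$ vectors $v$, by \eqref{eq:mink}.
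\end{proof}

\subsection{Local models}
Let $p\ge5$ and $\rho:\Gamma_{\Q_p}\to A_4$. Call $\rho$ \emph{admissible} if its inertia has order $1$ or $3$. The matrix $A=\bar\Theta/\bar\theta$ acts on $U_\rho\otimes E\subset\cD_\rho\otimes E$, and the reduced norm of $Av$ is $\tau(v)/\bar\theta^2=Q(v)/\alpha$.

\begin{definition}
A \emph{model} of $\rho$ is a pair $\cR=(\cO,\cI)$, where $\cO\subset\cD_\rho$ is an order isomorphic to $M_2(\Z_p)$, and $\cI=(\cO\otimes\fo)g$ for some $g\in(\cD_\rho\otimes E)^\times$. We put
\begin{gather*}
\Lambda_\cR=\{v\in U_\rho:Av\in\cI\},\qquad\theta_\cR=\bar\theta^2\nrd g,\qquad Q_\cR=\tau/\theta_\cR,\\
j(\cR)=\ord_p\cN\theta_\cR,\qquad e(\cR)=j(\cR)-\ord_p\det\Lambda_\cR.
\end{gather*}
The model is \emph{normalised} if $e(\cR)=0$, and \emph{maximal} if moreover $j(\cR)\le1$.
\end{definition}

The form $Q_\cR$ is integral on $\Lambda_\cR$. Its Gram determinant is $(\det\Lambda_\cR)^2/\theta_\cR^3$, whose norm has valuation $j-4e$. Hence $j(\cR)\ge4e(\cR)$. Replacing $\cR$ by $p\cR=(\cO,p\cI)$ increases $e$ by $1$ and $j$ by $4$.

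\begin{lemma}\label{lem:max}
There is a maximal model of $\rho$ if and only if $\rho$ is admissible. It is then unique, and it has $\Lambda_\cR=\Lambda_\rho$ and $Q_\cR=Q$ up to a unit. In particular $\cD_\rho$ is split for admissible $\rho$.
\end{lemma}
\begin{proof}
Let $\cR$ be maximal, and write $\Lambda=\Lambda_\cR$ and $j=j(\cR)$. The Gram determinant of $Q_\cR$ is $\alpha_\cR=\bar\theta_\cR^2/\theta_\cR$ up to a unit. So $\theta_\cR^3=\bar\alpha_\cR\cN\alpha_\cR$ is integral and cubefree. Thus $\theta_\cR=\theta$ and $\nrd g=\alpha^{-1}$, up to units.

By \eqref{eq:cross} the form $p^jt$ is integral on $\Lambda^*$. Taking $2\times2$ minors shows that $p^{2j}t$ is integral on $\Lambda^*\times\Lambda^*=p^{-j}\Lambda$, so $t$ is integral on $\Lambda$. Now \eqref{eq:inv} gives $\Lambda\subset\Lambda_\rho$. But $\ord_p\det\Lambda=\ord_p\cN\alpha\le\ord_p\det\Lambda_\rho$, with equality only for admissible $\rho$. So $\rho$ is admissible and $\Lambda=\Lambda_\rho$.

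Now let $\rho$ be admissible and $\Lambda=\Lambda_\rho$. The Gram determinant of $Q$ on $\Lambda$ is $\alpha$, up to a unit. So $Q$ is primitive at each prime above $p$, and it is not integral on any larger lattice. Comparing reduced norms, we see that the maximal models are the pairs with $\cI=(\cO\otimes\fo)A\Lambda$ and $\alpha\nrd\cI$ integral. Write $\dagger$ for quaternionic conjugation. The last condition says that $\cO\otimes\fo$ contains
\[\alpha(Av)(Av')^\dagger=Q(v,v')-\bar A(v\times v')\qquad\text{for all }v,v'\in\Lambda.\]
The possible orders are $\cO=\Z_p\oplus\cU$ with $\cU\subset U_\rho$ self-dual. So we must show that there is exactly one such $\cU$ for which $\cU\otimes\fo$ contains $\mathcal J=\bar A((\Lambda\times\Lambda)\otimes\fo)$. The dot product is integral on $\mathcal J$ by \eqref{eq:cross}, and $\det\mathcal J=\alpha$ up to a unit.

If $\rho$ is unramified, then $\mathcal J=\Lambda\otimes\fo$ and $\cU=\Lambda$. Otherwise $\Q_p\otimes E=\Q_p^2$, and we number the factors so that $\alpha_2$ is a unit. Then $\mathcal J_2$ is self-dual, which forces $\cU=\mathcal J_2$. The diagonal matrix $\bar A_1\bar A_2^{-1}$ has entries of valuation $1/3$. It therefore preserves $\Lambda$ and $\Lambda^*$, so $\mathcal J_1\subset\mathcal J_2$ as required.
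\end{proof}

\section{Null planes for $G_2$}\label{sec:G2}

\subsection{Fields to null planes}
Let $\cD=\Q\oplus U$ be a quaternion algebra over $\Q$, and put $H=\Aut\cD=\SO(U)$. Let $W=(\cD\otimes E)/\Q$, which has dimension $7$. Write its elements as $m=s+u$, with $s\in\sqrt{-3}\,\Q$ and $u\in U\otimes E$. Define an alternating trilinear form by summing over cyclic permutations:
\[\phi(m,m',m'')=\sum_{\rm cyc}\Tr\big(\det(u,u',\bar u'')+2s\langle u',\bar u''\rangle\big).\]
Put $y=\Tr(\omega u/\sqrt{-3})$, $z=\Tr(\omega\bar u/\sqrt{-3})$ and $s_0=2s/\sqrt{-3}$. Then
\begin{equation}\label{eq:std}
\tfrac13\phi=\det(y,y',y'')+\det(z,z',z'')+\sum_{\rm cyc}s_0(\langle y',z''\rangle-\langle z',y''\rangle).
\end{equation}
Choose a lattice $\cU\subset U$ of determinant $1$, and let $\cL_0=\{s_0\in\Z,\ y\in\cU,\ z\in\cU^*\}$. In a basis of $\cU$ and its dual basis, \eqref{eq:std} is the standard split three-form on $\Z^7$. So the stabiliser $G\subset\SL(W)$ of $\phi$ is the split group $G_2$, and it contains $H$.

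We recall some standard facts. The group $G$ preserves a quadratic form on $W$, for which $\cL_0$ is self-dual away from $6$. This identifies its Lie algebra $\mathfrak g$ with a subspace of $\wedge^2W$. A plane $\langle m,m'\rangle$ is \emph{null} if $\phi(m,m',\cdot)=0$, that is, if
\begin{equation}\label{eq:null}
\langle u,\bar u'\rangle=\langle\bar u,u'\rangle,\qquad u\times u'+u\times\bar u'+\bar u\times u'+2(su'-s'u)=0.
\end{equation}
The null planes form a flag variety of $G$ of dimension $5$. The stabiliser of a null plane $\Pi$ has Levi factor $\GL(\Pi)$. The vectors $x=m\wedge m'\neq0$ with $\langle m,m'\rangle$ null form the minimal nilpotent orbit $\Omega\subset\mathfrak g$. It carries a $G$-invariant volume form, homogeneous of degree $3$. For $x\in\Omega$ put
\[v(x)=-(u\times\bar u'+\bar u\times u'),\qquad a(x)=\langle u\times u',u\times u'\rangle,\]
and let $\Omega^\circ$ be the open set where $\cN a\ne0$.

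Over a field $k\supset\Q$, consider a \emph{triple} $(\rho,\iota,v)$. Here $\iota:\cD_\rho\to\cD\otimes k$ is an isomorphism, and $v\in U_\rho$ has $\cN\tau(v)\ne0$. For $v'\in U_\rho$ put
\begin{equation}\label{eq:M}
M(v')=(\bar\Theta v')(\bar\Theta v)^{-1}=\frac{\tau(v,v')+\Theta(v\times v')}{\tau(v)}\in\cD_\rho\otimes E.
\end{equation}
As $M(v)=1$, the map $\iota M$ embeds $U_\rho/kv$ in $W\otimes k$. Define
\[x(\rho,\iota,v)=\iota M(v')\wedge\iota M(v''),\qquad\text{where }\det(v,v',v'')=\cN\tau(v).\]
Let $dh$ be the invariant form on $H$ which equals $\det$ on its Lie algebra $(U,\times)$.

\begin{proposition}\label{prop:param}
The map $(\rho,\iota,v)\mapsto x(\rho,\iota,v)$ is a bijection from isomorphism classes of triples to $\Omega^\circ(k)$, and $\cN a(x)=\cN\tau(v)$. The form $dh\,dv$ corresponds to a $G$-invariant volume form $dx$ on $\Omega$.
\end{proposition}
\begin{proof}
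Suppress $\iota$, and let $s+u$ and $s'+u'$ be the classes of $M(v')$ and $M(v'')$. The first equation in \eqref{eq:null} holds because $\Theta\bar\Theta=1$. For all $w,w'$ we have
\[\Theta w\times\Theta w'=\bar\Theta(w\times w'),\qquad\Theta w\times\bar\Theta w'+\bar\Theta w\times\Theta w'=-w\times w'.\]
Take $w=v\times v'$ and $w'=v\times v''$, so that $w\times w'=\tau\bar\tau v$. Also $2s=\langle v',\zeta\rangle$ and $2s'=\langle v'',\zeta\rangle$, where $\zeta=(\Theta/\tau-\bar\Theta/\bar\tau)v$ is orthogonal to $v$. Hence $2(sw'-s'w)=-\tau\bar\tau\zeta$. It follows that
\[u\times u'=\frac{\bar\tau}\tau\bar\Theta v,\qquad u\times\bar u'+\bar u\times u'=-v,\qquad2(su'-s'u)=v-\frac{\bar\tau}\tau\bar\Theta v.\]
So $x\in\Omega$, with $v(x)=v$ and $a(x)=\bar\tau^2/\tau$.

Let $\mathrm{Fr}$ be the $H$-torsor of oriented orthonormal frames of $U$. Triples up to isomorphism are the $k$-points of the free quotient $(\mathrm{Fr}\times\{\tau\bar\tau\ne0\})/A_4$, and we have defined a morphism from this variety to $\Omega^\circ$. For any $x\in\Omega^\circ$ the vectors $u,u',u\times u'$ form a basis. Let $J(x)$ be the $E$-linear map which sends them to $\bar u,\bar u',v(x)$. On the image of our morphism $J=(\tau/\bar\tau)\Theta$, and its cyclically ordered eigenlines recover the frame up to $A_4$. So the morphism is injective. It is then dominant, as both varieties are irreducible of dimension $6$. Hence, on all of $\Omega^\circ$, the map $J$ is self-adjoint and traceless, with $J\bar J=1$, $J^3=\bar a/a$ and $\langle v,Jv\rangle=\bar a$. Thus $J$ always has distinct eigenvalues, and it defines a frame in which $\tau\bar\tau\neq0$ at $v(x)$. This gives the inverse morphism.

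The ratio of $dh\,dv$ to an invariant form on $\Omega$ is an $H$-invariant unit on $\Omega^\circ$, so it is a constant times $\tau^i\bar\tau^j$. Rationality gives $i=j$, and homogeneity gives $i+j=0$.
\end{proof}

For $k$ local and a function $\Phi$ on $\Omega(k)$, put $\Phi^H(\rho,v)=\int_{H(k)}\Phi(hx(\rho,\iota,v))\,dh$. Then
\begin{equation}\label{eq:int}
\int_{\Omega(k)}\Phi\,dx=\sum_{\rho:\ \cD_\rho\cong\cD\otimes k}\frac1{|\Aut\rho|}\int_{U_\rho}\Phi^H(\rho,v)\,dv.
\end{equation}
Let $\fm_G$ and $\fm_H$ be the invariant probability measures on $G(\A)/G(\Q)$ and $H(\A)/H(\Q)$. The Tamagawa number of $H$ is $2$. Those of $G$, and of the stabiliser of a point of $\Omega$ (an extension of $\SL_2$ by a unipotent group), are $1$; see \cite{Weil}. Let $\Phi\ge0$ be a function on $\Omega(\A)$ whose real component is supported in $\Omega^\circ(\R)$. Unfolding gives
\begin{align}
2\int\sum_{x\in\Omega(\Q)}\Phi(hx)\,d\fm_H(h)&=\sum_{\rho:\ \cD_\rho\cong\cD}\frac1{|\Aut\rho|}\sum_{v}\Phi^H(\rho,v),\label{eq:unfoldH}\\
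\int\sum_{x\in\Omega(\Q)}\Phi(gx)\,d\fm_G(g)&=\int_{\Omega(\A)}\Phi\,dx.\label{eq:siegel}
\end{align}

\subsection{Local functions}\label{sec:local}
In this subsection we work over $\Q_p$, where $p\ge5$ and $\cU$ is self-dual at $p$. Then $\cO=\Z_p\oplus\cU\cong M_2(\Z_p)$ and $\cL_0=(\cO\otimes\fo)/\Z_p$. The stabiliser $\cK_p\subset H(\Q_p)$ of $\cO$ has volume $1-p^{-2}$.

For $i\ge0$, let $\mathscr M_i$ be the set of left ideals $\cM=(\cO\otimes\fo)g$ which contain $1$ and have $\ord_p\cN(\nrd g)=-i$. They lie between $\cO\otimes\fo$ and $p^{-i}\cO\otimes\fo$, so $|\mathscr M_i|\le p^{Ci}$. Let $\cM_W$ be the image of $\cM$ in $W$.

Given $x=x(\rho,\iota,v)$ and $\cM\in\mathscr M_i$, we obtain a model
\begin{equation}\label{eq:model}
\cR=(\iota^{-1}\cO,\ \iota^{-1}(\cM)Av).
\end{equation}
For fixed $(\rho,v)$, this is a bijection from the pairs $(\iota,\cM)$ modulo $\cK_p$ to the models with $v\in\Lambda_\cR$ and $\ord_p\cN Q_\cR(v)=i$. We have $\Lambda_\cR=(\iota M)^{-1}\cM$. So $1\wedge x$ is $\cN a(x)/\det\Lambda_\cR$ times a primitive vector of $\wedge^3_{\Z_p}\cM$. Thus
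\begin{equation}\label{eq:je}
j(\cR)=\ord_p\cN a(x)-i,\qquad p^{-i-e(\cR)}\,1\wedge x\ \text{ is primitive in }\wedge^3\cM.
\end{equation}
Define
\[\Phi^\flat_{p,i}(x)=\one[\ord_p\cN a(x)\le i+1]\cdot\#\{\cM\in\mathscr M_i:1\wedge x\in p^i\wedge^3\cM\}.\]
This counts the $\cM$ with $e(\cR)\ge0$ and $j(\cR)\le1$, which says that $\cR$ is maximal. By Lemma \ref{lem:max},
\begin{equation}\label{eq:orb}
(\Phi_{p,i}^\flat)^H(\rho,v)=\vol(\cK_p)\,\one[\rho\text{ admissible},\ v\in\Lambda_\rho,\ \ord_p\cN Q(v)=i].
\end{equation}

The set $\mathscr M_1$ has $\kappa_p(p+1)$ elements. The next lemma splits the corresponding conditions into translates of the standard one.

\begin{lemma}\label{lem:split}
Let $\cM\in\mathscr M_1$. Then $\cM_W=\cL_0+p^{-1}\Pi_0$, where $\Pi_0\subset\cL_0$ is a primitive null plane. Let $x_0$ generate $\wedge^2\Pi_0$. There are $p+1$ lattices $\cL\subset\cM_W$ in the $G(\Q_p)$-orbit of $\cL_0$, canonically attached to $\cM$, such that each $x\in\Omega(\Q_p)$ which is primitive in $\wedge^2\cM_W$ lies in $\wedge^2\cL$ for exactly one of them. They are $\cL_c=\exp(cx_0/p)\cL_0$ for $c\in\Z/p\Z$, and one further lattice $\cL_\infty$.
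\end{lemma}
\begin{proof}
We may identify $\cO\otimes\fo$ with $M_2(\Z_p)^2$ so that $g=(\operatorname{diag}(1,p^{-1}),1)$. Then $\Pi_0$ is spanned by $(E_{12},0)$ and $(E_{22},0)$, where the $E_{ij}$ are matrix units. In the first factor we have $s=0$, $u=E_{12}$, $s'=1/4$, $u'=\frac12\operatorname{diag}(-1,1)$ and $\bar u=\bar u'=0$. Since $u\times u'=\frac12[u,u']=u/2$, equations \eqref{eq:null} hold.

The group $G(\Z_p)$ is transitive on null planes. So $\cL_0$ has a weight basis $b_0,\dots,b_6$ with $\Pi_0=\langle b_1,b_2\rangle$, where $b_0$ has weight zero and $b_1,\dots,b_6$ run around the hexagon of short roots. The quotient $\cM_W/\cM_W^*$ is a split quadratic space over $\mathbb F_p$ with basis $b_1/p,b_2/p,b_4,b_5$. Our lattices are the preimages of the isotropic planes in the same ruling as $\langle b_4,b_5\rangle$. The plane $\langle b_1/p,b_2/p\rangle$ gives $\cL_\infty$, which is the translate of $\cL_0$ by a cocharacter. The other planes give the $\cL_c$. Any two of these lattices meet in $\cM_W^*$.

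We must show that, for each null plane $\Pi$, the lattice $\Pi\cap\cM_W$ lies in exactly one $\cL$. An Iwahori subgroup of $G(\Z_p)$ which fixes $\Pi_0$ modulo $p$ preserves $\cM_W$ and permutes the $\cL$. By the Bruhat decomposition we may therefore assume that $\Pi=\langle b_i,b_{i+1}\rangle$ is an edge of the hexagon. Then $\Pi\cap\cM_W$ lies in $\cL_\infty$ for $i=6,1,2$, and in $\cL_0$ for $i=3,4,5$. It never lies in $\cM_W^*$.
\end{proof}

Let $\mathscr L_{p,1}$ be the set of these pairs $(\cM,\cL)$, and let $\mathscr L_{p,0}$ consist of $(\cO\otimes\fo,\cL_0)$. We denote a pair by its lattice $\cL$. For $i\le1$ put
\[\Phi_{p,i}(x)=\#\{\cL\in\mathscr L_{p,i}:x\in p^i\wedge^2\cL\}.\]
For $i\le1$ the element $1$ is primitive in $\cM$. So Lemma \ref{lem:split} and \eqref{eq:je} give
\begin{equation}\label{eq:flat}
\Phi_{p,i}^\flat=\Phi_{p,i}\cdot\one[\ord_p\cN a\le i+1]\qquad(i\le1).
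\end{equation}

We shall need the masses
\[\sigma_p(i)=\frac1{\vol\cK_p}\int\Phi_{p,i}^\flat\,dx,\qquad\sigma'_p(j)=\frac1{\vol\cK_p}\sum_{i\le1}\int_{\ord_p\cN a=i+j}\Phi_{p,i}\,dx.\]
Let $m_p(j)$ be the maximum over $\rho$ of the number of normalised models with $j(\cR)=j$ for which some $v\in\Lambda_\cR$ has $\ord_p\cN Q_\cR(v)\le1$.

\begin{lemma}\label{lem:mass}
We have $\sum_i\sigma_p(i)=1+\kappa_p/p$ and $\sigma_p(1)=\kappa_p/p+O(p^{-2})$. Moreover, for some $0<\eta<1/8$,
\[\sum_{j\ge2}p^{\eta j}\big(\sigma_p(j)+\sigma_p'(j)+p^{-j}m_p(j)\big)\ll p^{-3/2}.\]
\end{lemma}
\begin{proof}
We compute $\sigma_p$ from \eqref{eq:int} and \eqref{eq:orb}. The sum of $1/|\Aut\rho|$ is $1$ over the unramified $\rho$, and $\kappa_p$ over the ramified admissible $\rho$. The volume of $\Lambda_\rho$ is $1$ and $1/p$ respectively, which gives the first claim. For unramified $\rho$, the equation $\cN Q=0$ defines two distinct smooth conics modulo $p$. They are rational if $\kappa_p=2$ and conjugate otherwise. For ramified $\rho$, the form $\cN Q$ is non-zero modulo $p$. This gives the second claim, and also $\sum_{j\ge2}\sigma_p(j)\ll p^{-2}$.

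The volume of $\Omega\cap\wedge^2\cL_0$ can be computed with $\cD=M_2(\Q)$. It is $1+O(p^{-3})$, because $\#\Omega(\mathbb F_p)=p^6-1$. Hence
\[\sum_j\sigma_p'(j)=\big(1+\kappa_p(p+1)^2p^{-3}\big)(1+O(p^{-2})).\]
By \eqref{eq:flat}, the terms with $j\le1$ contribute $\sigma_p(0)+\sigma_p(1)$. So $\sum_{j\ge2}\sigma'_p(j)\ll p^{-2}$.

A polynomial over $\Z_p$ of bounded degree, whose content has bounded valuation, is divisible by $p^j$ on a set of measure $O(p^{C-j/C})$. We apply this to $\cN Q$, and to $\cN a$ on the six standard affine charts which cover the primitive vectors of $\Omega\cap\wedge^2\cL_0$. For $i\le1$ the function $\Phi_{p,i}$ is $O(p^2)$ and is supported in $p^{-1}\wedge^2\cL_0$. So $\sigma_p(j)+\sigma_p'(j)\ll\min(p^{-2},p^{C-j/C})$ for $j\ge2$, which suffices for these two terms.

Finally, let $\cR$ be counted by $m_p(j)$. Then $\Lambda_\cR$ has volume $p^{-j}$. The quartic form $\cN Q_\cR$ attains its least valuation on a proportion at least $1-4/p$ of $\Lambda_\cR$. By \eqref{eq:int}, \eqref{eq:je} and Lemma \ref{lem:split}, each such model contributes $\gg p^{-j}$ to $\sigma'_p(j)$. Thus $p^{-j}m_p(j)\ll\sigma_p'(j)$.
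\end{proof}

\subsection{Equidistribution}
Now let $\cD$ be indefinite, and let $\cU$ be self-dual outside $S$. We identify $\cD\otimes\R$ with a fixed split algebra. Then $W\otimes\R$, a norm on it, $G(\R)$ and $H(\R)$ do not depend on $\cD$. Let $\cX$ be the space of lattices in $W\otimes\R$ on which $\phi/3$ is the standard form. This is the fixed congruence quotient $G_2(\R)/G_2(\Z)$.

\begin{lemma}\label{lem:cusp}
Let $\lambda,R,Z\ge1$.
\begin{enumerate}
\item Suppose that $\cL\in\cX$ meets a null plane in a lattice of rank $2$ whose successive minima lie in $[\lambda^{-1},\lambda]$. Then $\lambda_1(\cL)\gg\lambda^{-C}$.
\item The integral of $\#\{x\in\Omega\cap\wedge^2\cL:\|x\|\le Z\}$ over the $\cL\in\cX$ with $\lambda_1(\cL)<1/R$ is $O(Z^CR^{-\eta})$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many $G_2(\Z)$-orbits of rational null planes $\Pi$. Write $\cL=kgn\Z^7$, with $k$ in a fixed compact set, $g\in\GL(\Pi)$, and $n$ in the unipotent radical of the stabiliser of $\Pi$. Modulo $G_2(\Z)$ we can take $g^{\pm1}\ll\lambda$ and $n\ll1$. This proves (1).

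For (2) we unfold the integral over pairs $(\cL,x)$ with $x$ primitive. The pairs with $\|x\|\le r$ have measure proportional to $r^3$. The shape of the corresponding plane lattice is independent of $r$, and is distributed by Haar measure on $\SL_2(\R)/\SL_2(\Z)$. We may assume that $Z\le R^\eta$. By (1), if $\lambda_1(\cL)<1/R$ then either $\|x\|\ll R^{-\eta}$, or the shape has a vector of length $O(R^{-\eta})$. Each primitive $x$ has at most $Z/\|x\|$ positive multiples to be counted, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:inter}
The Lie algebra $\mathfrak h$ of $H$ has trivial centraliser in $\mathfrak g$. A proper subalgebra $\fs\subset\mathfrak g\otimes\R$ which contains $\mathfrak h$ is one of the following: $\mathfrak h$, the annihilator of $\sqrt{-3}\in W$, or the centraliser of $m\mapsto\bar m$.
\end{lemma}
\begin{proof}
An element of $G(\R)$ which centralises $\mathfrak h$ acts on $(y,z)$ through $\GL_2(\R)$. By \eqref{eq:std} it preserves the cubic $y^3+z^3$, so it is the identity or $m\mapsto\bar m$. In particular $\mathfrak h$ lies in no proper parabolic subalgebra, even over $\mathbb C$, and $\fs$ is semisimple. If $\fs\neq\mathfrak h$, then $\fs$ has type $A_2$ or $A_1\times A_1$. In the first case it is the annihilator of a vector, which is killed by $\mathfrak h$. In the second case it is the centraliser of a unique involution, which is real and centralises $\mathfrak h$.
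\end{proof}

Let $\fs$ be one of these subalgebras, with basis $e_1,\dots,e_r$. Let $\mathbf v_\fs$ be $(e_1\wedge\dots\wedge e_r)^{\otimes2}$ divided by the Gram determinant of the Killing form of $\mathfrak g$ on this basis. If the corresponding group has a closed orbit through $\cL\in\cX$, let $\disc_\fs(\cL)$ be the denominator of $\mathbf v_\fs$ with respect to the lattice $\mathfrak g\cap\operatorname{End}\cL$.

The identity component $H^+$ of $H(\R)$ has no compact factors. So by Lemma \ref{lem:inter} we may use the following result.

\begin{theorem}[{\cite[Thm.~1.3 and Prop.~17.1]{EMV}}]\label{thm:EMV}
Let $\fm$ be the invariant probability measure on a closed orbit $H^+\cL\subset\cX$. For every $V\ge C$ there is a group $H^+\subset H'\subset G(\R)$ such that $H'\cL$ is closed of volume at most $V$, and
\[|\fm(F)-\fm_{H'\cL}(F)|\le V^{-\eta}\mathcal S(F)\qquad\text{for all }F\in C_c^\infty(\cX).\]
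Here $\mathcal S$ is a Sobolev norm of fixed order $d_0\geq2$, with a weight which is polynomially bounded in $1/\lambda_1$. If $H'$ has Lie algebra $\fs\ne\mathfrak g$, then $\vol(H'\cL)\gg\disc_\fs(\cL)^\eta$.
\end{theorem}

For $\ell$ squarefree and prime to $q$, put $\mathscr L(\ell)=\prod_{p\mid\ell}\mathscr L_{p,1}$. Each element gives a lattice $\cL\subset W$ which agrees with $\cL_0$ away from $\ell$. For $g\in G(\A)$ put
\[\cL[g]=g_\infty\big(W\cap g_f^{-1}(\cL\otimes\hat\Z)\big).\]
This lies in $\cX$ by strong approximation. Say that a smooth function $F$ on $G(\A)/G(\Q)$ has \emph{complexity at most $R$} relative to $\cL$ if it satisfies three conditions:
\begin{itemize}
\item it is invariant under a principal congruence subgroup, of level at most $R$, of the stabiliser of $\cL\otimes\hat\Z$;
\item it vanishes when $\lambda_1(\cL[g])<1/R$;
\item its derivatives along $G(\R)$ of order at most $d_0$ are bounded by $R$.
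\end{itemize}

\begin{proposition}\label{prop:equi}
Suppose that $F_\cL$ has complexity at most $R$ relative to $\cL$, for each $\cL\in\mathscr L(\ell)$. Then
\[\sum_{\cL\in\mathscr L(\ell)}|\fm_H(F_\cL)-\fm_G(F_\cL)|\ll R^C\ell^{2-\eta}.\]
\end{proposition}
\begin{proof}
The image $\fm$ of $\fm_H$ under $h\mapsto\cL[h]$ is a convex combination of the measures on closed $H^+$-orbits. The three tensors $\mathbf v_\fs$ are rational and $H$-invariant, so $\disc_\fs(\cL[h])=\disc_\fs(\cL)$. Let $d(\cL)$ be the product of the primes $p\mid\ell$ which divide all three discriminants. Take $V$ to be a small power of $d(\cL)$ in Theorem \ref{thm:EMV}. Unless $d(\cL)$ is bounded, this forces $H'=G(\R)$. So $\fm(F)=\int_\cX F+O(d(\cL)^{-\eta}\mathcal S(F))$.

We pass to higher level by an argument from \cite[\S1]{EMV}. The function $F_\cL$ lives on a connected cover of $\cX$ of degree at most $R^C$. Let $F'$ be the average of $F_\cL-\fm_G(F_\cL)$ along a unipotent segment of length $r$ in $H^+$. Matrix coefficients of $G_2(\R)$ decay uniformly and polynomially \cite{Cow79}, so $\fm_G(|F'|^2)\ll R^Cr^{-\eta}$. Bound $|F'|^2$ by its sum over the fibres of the cover. This sum is a constant plus a function of Sobolev norm $O((rR)^C)$. Since $\fm_H$ is $H^+$-invariant, we obtain
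\[|\fm_H(F_\cL)-\fm_G(F_\cL)|^2\le\fm_H(|F'|^2)\ll R^C\big(r^{-\eta}+r^Cd(\cL)^{-\eta}\big).\]
A suitable choice of $r$ makes this $O(R^Cd(\cL)^{-\eta})$.

It remains to show that $d(\cL)$ is usually large. The plane $\Pi_0$ of Lemma \ref{lem:split} is not orthogonal to $\sqrt{-3}$, and it is not equal to its conjugate. So $x_0$ lies in none of the three $\fs\otimes\Q_p$. These algebras are self-normalising, so $x_0\mathbf v_\fs\ne0$. Under $\cO\cong M_2(\Z_p)$, the tensor $x_0\mathbf v_\fs$ comes from a fixed tensor over $E$. It is therefore non-zero modulo $p$ once $p>C$. The polynomial $c\mapsto\exp(-cx_0/p)\mathbf v_\fs$ then has bounded degree and a non-integral linear coefficient. By interpolation it is integral for only $O(1)$ classes $c\bmod p$. Hence
\[\sum_\cL d(\cL)^{-\eta}\le\prod_{p\mid\ell}2(p+1)(C+p^{1-\eta})\ll\ell^{2-\eta+\eps}.\qedhere\]
\end{proof}

\section{$A_4$-quartics with restricted ramification}\label{sec:key}

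For $\rho\in\cF_S$ the algebra $\cD_\rho$ is split outside $S\cup\{\infty\}$, by Lemma \ref{lem:max}. So Theorem \ref{thm:key} follows from Hilbert reciprocity when $\prod\epsilon(\rho_\nu)=-1$. We treat the remaining case according to the signature.

\subsection{Proof of Theorem \ref{thm:key}: complex fields}
Assume that $\rho_\infty\ne1$ and $\prod\epsilon(\rho_\nu)=1$. Let $\cD$ be the quaternion algebra which is split outside $S$ and has $\cD\otimes\Q_\nu\cong\cD_{\rho_\nu}$ for $\nu\in S\cup\{\infty\}$. It is indefinite, and $\cD_\rho\cong\cD$ for each $\rho$ that we count.

\subsubsection{Set-up}
Let $T$ be large. We use the parameters
\[K=T^{\eta_0},\qquad B=K^2T^{1/3},\qquad D=K^{C_1},\qquad R=D^{C_2},\qquad P=R^{C_3}.\]
Here $C_1,C_2,C_3$ are large absolute constants chosen in this order, and $\eta_0>0$ is then chosen small. The constants $C$ and $\eta$ do not depend on these choices. Call an error \emph{acceptable} if it is $O(q^CT^\eps B^3/K)$.

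Let $\varpi:\R\to[0,1]$ be smooth and supported in $[1/2,2]$, with derivatives of order at most $d_0$ bounded by $K$. We shall prove that
\begin{equation}\label{eq:smooth}
\Sigma:=\sum_\rho\frac{\varpi(f_S(\rho)/T)}{f_S(\rho)}=\frac{2\fc_S}{\prod_\nu|\Aut\rho_\nu|}\int\varpi(u)\frac{du}u+O\Big(\frac{q^CT^\eps}K\Big),
\end{equation}
where $\rho\in\cF_S$ has the given localisations. Theorem \ref{thm:key} then follows by approximating $\frac u2\one_{(1,3/2]}(u)$ from above and below, and summing over a geometric sequence of $T$. By Proposition \ref{prop:upper}(1) we may assume that $q\le K$.

For $p\in S$, fix $\iota_p:\cD_{\rho_p}\cong\cD\otimes\Q_p$. Choose $\cU$ of determinant $1$ which contains $\iota_p\Lambda_{\rho_p}$ at each $p\in S$ and is self-dual outside $S$. For $p\in S$, let $\cK_p\subset H(\Q_p)$ be the stabiliser of $\iota_p\Lambda_{\rho_p}$. Then $\cK=\prod_p\cK_p$ has volume $\gg q^{-C}$. Let $\cV_p\subset\Lambda_{\rho_p}$ be the set on which $\ord_p\cN\tau$ takes its least value $o_p$. We have $o_p\le C$, so $q_0=\prod_{p\in S}p^{o_p}\le q^C$. Let $\Phi_p$ be the indicator function of
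\[\{x(\rho_p,h\iota_p,v):h\in\cK_p,\ v\in\cV_p\}.\]
Then $\Phi_p^H(\rho,v)=\vol(\cK_p)\one[\rho=\rho_p,\ v\in\cV_p]$.

The function $\Phi_p$ is supported in $p^{-C}\wedge^2\cL_0$, by \eqref{eq:M}. It also depends only on $x$ modulo $p^C\wedge^2\cL_0$. To see this, let $x$ be in the support and let $x'\equiv x\bmod p^n$. Then $v(x')$ and $J(x')$ are congruent to $v(x)$ and $J(x)$ modulo $p^{n-C}$, and the differences of the eigenvalues of $J(x)$ have bounded valuation. So for large $n$ there is a unique rotation, congruent to $1$ modulo $p^{n-C}$, which takes the eigenlines of $J(x)$ to those of $J(x')$. By uniqueness it is defined over $\Q_p$. It therefore lies in $\cK_p$, and $x'$ is in the support.

Fix a smooth non-zero function $\Phi_\infty\ge0$ of compact support in $\Omega^\circ(\R)$. Then $\Psi=\Phi_\infty^H$ is smooth and of compact support on $U_{\rho_\infty}$. Put
\[\mathfrak v=\int\Psi\,dv\prod_{p\in S}\vol\cV_p\gg q^{-C}.\]
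Fix also a smooth $\chi:\cX\to[0,1]$ with bounded derivatives, equal to $1$ where $\lambda_1\ge1/R$ and to $0$ where $\lambda_1\le1/(2R)$.

Let $\ell$ be prime to $q$, and write $\ell=\ell_1\ell_2$ with $\ell_2$ its powerful part. For $\cL\in\mathscr L(\ell_1)$ and $d$ squarefree and prime to $q\ell_2$, define a function on $\Omega(\A)$ by
\begin{multline*}
\Phi_{\ell,\cL,d}(x)=\Phi_\infty\Big(\frac{x_\infty}B\Big)\varpi\Big(\frac{\cN a(x_\infty)}{q_0\ell T}\Big)\prod_{p\in S}\Phi_p(x_p)\prod_{p\mid\ell_2}\Phi^\flat_{p,\ord_p\ell}(x_p)\\
\times\prod_{p\nmid q\ell_2}\one[x_p\in\ell\wedge^2\cL_p]\prod_{p\mid d}\one[p^2\ell\mid\cN a(x_p)].
\end{multline*}
It vanishes unless $\ell\asymp B^4/(q_0T)=K^8T^{1/3}/q_0$, and on its support $\|x_\infty\|/\ell\ll K^C$. By \eqref{eq:flat}, the sum $\sum_{\cL,d}\mu(d)\Phi_{\ell,\cL,d}$ has the factor $\Phi_{p,\ord_p\ell}^\flat$ at every $p\notin S$. Put
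\[F_{\ell,\cL,d}(g)=\chi(\cL[g])\sum_{x\in\Omega(\Q)}\Phi_{\ell,\cL,d}(gx),\qquad
\mathcal C=\frac2{\vol\cK}\sum_{\ell:\,\ell_2\le D}\ \sum_{\cL,d}\mu(d)\,\fm_H(F_{\ell,\cL,d}).\]
We evaluate $\mathcal C$ in two ways.

\subsubsection{The cutoff}
Suppose that $x=x(\rho,\iota,v)$ is rational, that $h\in H(\A)$, that $\ell_2\le D$, and that $\Phi_{\ell,\cL,1}(hx)\ne0$. For each $p\notin S$ we have an ideal $\cM_p$. It is part of the datum $\cL$ if $p\nmid\ell_2$, and it is the one counted by $\Phi^\flat$ if $p\mid\ell_2$. Let $\cR_p$ be the model \eqref{eq:model} defined by $h_p\iota$ and $\cM_p$. Then $e(\cR_p)\ge0$. Let $\Lambda\subset U_\rho$ be the lattice which equals $\Lambda_{\cR_p}$ at $p\notin S$ and $\Lambda_\rho$ at $p\in S$. It contains $v$, and $\|v\|\asymp B$.

\begin{lemma}\label{lem:cut}
If every $\cR_p$ is maximal and $\sk(\rho)\le K$, then $\chi(\cL[h])=1$. In general, if $\chi(\cL[h])\ne0$ then $\lambda_3(\Lambda)\ll R^CB$.
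\end{lemma}
\begin{proof}
The map $h_\infty\iota M$ identifies the plane of $h_\infty x$ with $(U_\rho/\Q v)\otimes\R$. It multiplies lengths by $\asymp1/B$, because $h_\infty x/B$ lies in a fixed compact subset of $\Omega^\circ(\R)$. Let $\mathcal P$ be the preimage of $\cL[h]$, and let $\Lambda'$ be the image of $\Lambda$ in $U_\rho/\Q v$. At the primes dividing $q\ell_2$, these two lattices are commensurable with total index at most $D^C$. This follows from \eqref{eq:M} for $p\in S$, and from $\cL_0\subset\cM_W\subset\ell^{-1}\cL_0$ for $p\mid\ell_2$. At the other primes $\cL_p\subset\cM_W$, so $\mathcal P\subset\Lambda'$. By \eqref{eq:je} there is equality when $e(\cR_p)=0$.

In the first case $\Lambda=\Lambda_\rho$. By \eqref{eq:mink}, both minima of $\Lambda'$ are within a factor $K^C$ of $B$. Lemma \ref{lem:cusp}(1) gives $\lambda_1(\cL[h])\gg D^{-C}$, which suffices for $C_2$ large.

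In the second case, some multiple $nh_\infty x/\ell$ with $1\le n\le D^C$ lies in $\wedge^2\cL[h]$. So $\mathcal P$ has covolume $O(D^CB^2)$. Also $\lambda_1(\mathcal P)\gg B/R$. Hence $\lambda_2(\Lambda')\ll R^CB$, and we lift two independent short vectors to $\Lambda$ and reduce them modulo $v$.
\end{proof}

\subsubsection{Counting by fields}
\begin{lemma}\label{lem:first}
We have $\mathcal C=\mathfrak vB^3\Sigma$ up to an acceptable error.
\end{lemma}
\begin{proof}
Unfold as in \eqref{eq:unfoldH} and use \eqref{eq:orb}. We obtain a sum over the $\rho$ which have the given localisations and are admissible outside $S$, and over the $v\in\Lambda_\rho$ which lie in each $\cV_p$. The integer $\ell$ is the part of $\cN Q(v)$ prime to $q$, subject to $\ell_2\le D$, and $\cN a=q_0\ell f_S$. Such $\rho$ are surjective, since $f_S>1$ and $\rho_\infty\neq1$. The weight of $(\rho,v)$ lies between $0$ and $\varpi(f_S/T)\Psi(v/B)$. By Lemma \ref{lem:cut}, it equals the upper bound when $\sk(\rho)\le K$, and it vanishes unless $\sk(\rho)\ll R^C$.

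By Proposition \ref{prop:upper}(1) and \eqref{eq:mink}, the $\rho$ with $K<\sk(\rho)\ll R^C$ contribute $O(q^CT^\eps B^3(K^{-1}+R^CT^{-1/6}))$, which is acceptable. For the other $\rho$, Proposition \ref{prop:upper}(2) removes the condition $\ell_2\le D$ with an acceptable error. These $\rho$ have $\lambda_3(\Lambda_\rho)\ll qB/K$, so
\[\sum_{v\in\Lambda_\rho}\Psi(v/B)\prod_{p\in S}\one_{\cV_p}(v)=\frac{\mathfrak vB^3}{f_S}+O\Big(\frac{q^CB^3}{TK}\Big).\]
Sum over $\rho$, and restore those with $\sk(\rho)>K$ by Proposition \ref{prop:upper}(1).
\end{proof}

\subsubsection{The tail of the sieve}
\begin{lemma}\label{lem:tail}
The terms of $\mathcal C$ with $d>P$ contribute $O(R^CT^{1+\eps}P^{-\eta})$, which is acceptable.
\end{lemma}
\begin{proof}
Take absolute values and unfold. By \eqref{eq:model} we must count tuples $(\rho,(\cR_p)_{p\notin S},v,\cL,d)$, each with weight $O(1)$. Write $\cR_p=p^{e_p}\cR_p'$ with $\cR_p'$ normalised. Put $e=\prod p^{e_p}$ and $b=\prod p^{j(\cR_p')}$, and let $k$ be the powerful part of $b$. By \eqref{eq:je} we have $T/2\le e^4b\le2T$ and $d^2\mid e^4k$. In particular $e^4k>P^2$.

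Fix $\rho$ and the models. There are $O(T^\eps)$ choices of $d$. As $|\det\Lambda|\ge e^3b\gg T/e$, Lemma \ref{lem:cut} leaves $O(R^Ce)$ choices of $v$. By Lemma \ref{lem:split} there are then at most $\prod_{p\mid e}(p+1)\ll eT^\eps$ choices of $\cL$.

Next fix $\psi$ and $k$, and let $f_S$ be the product of the primes outside $S$ which ramify in $\psi$. For $p\nmid qk$ the model $\cR_p'$ is maximal. So it is unique, $\rho$ is admissible at $p$, and $b=kf_S/\gcd(k,f_S)$. For $p\mid k$ we have $p\nmid\ell_2$, so there are at most $m_p(\ord_pk)$ choices of $\cR_p'$. Let $V_\psi$ be $V_4$ with Galois acting through $\psi$. Let $\Sel_S(\psi)\subset H^1(\Q,V_\psi)$ be the group of classes which are unramified at all primes outside $S$. The number of $\rho$ is at most $|\Sel_S(\psi)|\prod_{p\mid k}4$.

We insert the factor $\frac{2T}{e^4b}\big(\frac{e^4k}{P^2}\big)^\eta\ge1$, with $\eta$ as in Lemma \ref{lem:mass}. The total is then
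\[\ll\frac{R^CT^{1+\eps}}{P^{2\eta}}\sum_{f_S(\psi)\le2T}\frac{|\Sel_S(\psi)|}{f_S}\sum_ee^{4\eta-2}\sum_k\frac{\gcd(k,f_S)}{k^{1-\eta}}\prod_{p\mid k}4m_p(\ord_pk).\]
The sum over $e$ converges. By Lemma \ref{lem:mass}, the sum over $k$ is $\ll\prod_{p\mid f_S}(1+Cp^{-1/2})\ll T^\eps$. For $\psi\ne1$, the non-zero classes in $\Sel_S(\psi)$ correspond three-to-one to elements of $\cF_S$. So the sum over $\psi$ is $O(q^CT^\eps)$, by Proposition \ref{prop:upper}(1).
\end{proof}

\subsubsection{Counting by orbits}
For $d\le P$, the function $F_{\ell,\cL,d}$ has complexity at most $P^C$ relative to $\cL$. Indeed its level divides $(q\ell_2d)^C$, and at most $R^C$ vectors $x$ contribute at any point of the support of $\chi$. By Proposition \ref{prop:equi}, we may replace $\fm_H$ by $\fm_G$ in these terms with error
\[\ll P^C\sum_{\ell\ll K^8T^{1/3}}\ell^{2-\eta}\ll P^CT^{1-\eta}.\]
This is acceptable for $\eta_0$ small.

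We then make three changes, in the following order.
\begin{itemize}
\item We restore the terms with $d>P$. By \eqref{eq:siegel} and Lemma \ref{lem:mass}, this costs $O(B^3T^\eps P^{-1/3})$.
\item We remove $\chi$. Now $\sum_d\mu(d)\Phi_{\ell,\cL,d}$ lies between $0$ and $\Phi_{\ell,\cL,1}$, and there are $O(K^CT^{1+\eps})$ pairs $(\ell,\cL)$. So by Lemma \ref{lem:cusp}(2) this costs $O(D^CT^{1+\eps}R^{-\eta})$.
\item We restore the terms with $\ell_2>D$. By \eqref{eq:siegel} and Lemma \ref{lem:mass}, this costs $O(B^3T^\eps D^{-\eta})$.
\end{itemize}
All three errors are acceptable. Put $\sigma(\ell)=\prod_{p\notin S}\sigma_p(\ord_p\ell)$. By \eqref{eq:siegel} and \eqref{eq:int}, up to an acceptable error we have
\[\mathcal C=\frac{2\prod_{p\in S}\vol\cV_p}{\prod_\nu|\Aut\rho_\nu|}\int\Psi(v/B)\sum_{\gcd(\ell,q)=1}\sigma(\ell)\,\varpi\Big(\frac{\cN\tau(v)}{q_0\ell T}\Big)\,dv.\]
By Lemma \ref{lem:mass}, the series $\sum\sigma(\ell)\ell^{-s}$ is $\zeta_E(1+s)$ times a function which is holomorphic and $O(q^C)$ for $\re s\ge-\eta$. At $s=0$ its Euler factors agree with those of $\prod_{p\notin S}(1+\kappa_pp^{-1-s})$, so its residue there is $\fc_S$. By Mellin inversion the inner sum is
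\[\fc_S\int\varpi(u)\frac{du}u+O(K^CT^{-\eta}).\]
Comparing with Lemma \ref{lem:first} and dividing by $\mathfrak vB^3$ gives \eqref{eq:smooth}. \qed

\subsection{Proof of Theorem \ref{thm:key}: totally real fields}
\subsubsection{Cubic characters}
Fix characters $\psi_p$ of order dividing $3$, for $p\in S$. The number of $\psi\ne1$ with these localisations and $f_S(\psi)\le T$ is
\begin{equation}\label{eq:psi}
3^{-|S|}\fc_ST+O(q^CT^{1-\eta}).
\end{equation}
Indeed $\psi$ is a fixed character times $(\frac\cdot I)_3$, where $I\subset\fo$ has squarefree norm prime to $q$, and the values $(\frac pI)_3$ for $p\in S$ are prescribed. Orthogonality leads to the series $\sum_I(\frac nI)_3\cN I^{-s}$ for $n\mid q^2$. Each is a Hecke $L$-function times a product which converges absolutely for $\re s>1/2$, and only $n=1$ gives a pole. Perron's formula and the convexity bound give \eqref{eq:psi}.

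\subsubsection{Duality}
The module $V_\psi$ is self-dual. If $\psi_\nu=1$, then a local class is a pair $\xi=(a,b)$ of square classes. In terms of Hilbert symbols, the Tate pairing is $\langle\xi,\xi'\rangle=(a,b')(a',b)$, and $\epsilon(\xi)=(-a,-b)$. So
\begin{equation}\label{eq:quad}
\epsilon(\xi+\xi')\epsilon(0)=\epsilon(\xi)\epsilon(\xi')\langle\xi,\xi'\rangle.
\end{equation}
The same holds when $\psi_p\ne1$, by restriction to the cubic extension. In that case $H^0=0$, and $H^1$ is trivial for odd $p$ and has order $4$ for $p=2$.

Let $\cH=\prod_{\nu\in S\cup\{\infty\}}H^1(\Q_\nu,V_\psi)$. Its order is $\prod_\nu|H^0(\Q_\nu,V_\psi)|^2\le q^C$. For a function $\varphi$ on $\cH$ put
\[\hat\varphi(\xi)=\prod_\nu|H^0(\Q_\nu,V_\psi)|^{-1}\sum_{\xi'\in\cH}\varphi(\xi')\langle\xi,\xi'\rangle.\]
By Poitou--Tate duality \cite[Ch.~VIII]{NSW}, the image of $\Sel_S(\psi)$ in $\cH$ is its own orthogonal complement. Hence
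\begin{equation}\label{eq:poisson}
\sum_{\xi\in\Sel_S(\psi)}\varphi(\xi)=\sum_{\xi\in\Sel_S(\psi)}\hat\varphi(\xi).
\end{equation}
The product $\epsilon$ of the local signs is trivial on that image, by reciprocity. Together with \eqref{eq:quad}, this gives $\hat\epsilon=\epsilon$.

Let $|\varphi|\le1$, and suppose that $\varphi$ is invariant under $A_4/V_4$ at each place. The orbits of this action are the conjugacy classes $\rho_\nu$, and the orbit of $\rho_\nu$ has $3|H^0|/|\Aut\rho_\nu|$ elements. So Theorem \ref{thm:key} is equivalent to the bound
\begin{equation}\label{eq:E}
\mathcal E(\varphi):=\sum_\psi\sum_{0\ne\xi\in\Sel_S(\psi)}\varphi(\xi)-3^{-|S|}\fc_ST\big(\hat\varphi(0)+\widehat{\epsilon\varphi}(0)\big)\ll q^CT^{1-\eta},
\end{equation}
where $\psi$ is as in \eqref{eq:psi}. We have proved this when $\varphi$ vanishes on $\{\xi_\infty=0\}$.

Since $\hat\epsilon=\epsilon$, the term $\widehat{\epsilon\varphi}(0)$ is unchanged when $\varphi$ is replaced by $\hat\varphi$. So \eqref{eq:psi} and \eqref{eq:poisson} give $\mathcal E(\varphi)=\mathcal E(\hat\varphi)+O(q^CT^{1-\eta})$. The group $H^1(\R,V_4)$ has order $4$, and on it
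\[\one_{0}=\tfrac13\one_{\ne0}+\big(\one_0-\tfrac13\one_{\ne0}\big).\]
The first summand vanishes at $0$, and so does the Fourier transform of the second. Hence \eqref{eq:E} holds for all $\varphi$. \qed

\subsection{Proof of Corollary \ref{cor:cl}}
By Shapiro's lemma and class field theory, $\#\Cl_F[2]$ is the number of classes in $H^1(\Q,V_\psi)$ which are unramified at every prime and trivial at infinity. Take $S=\{2,3\}$, and let $\varphi$ be the indicator function of these conditions. Then $\epsilon\varphi=\varphi$ and $\hat\varphi(0)=1/4$. By \eqref{eq:psi} and \eqref{eq:E}, the mean number of non-zero classes is $1/2+O(X^{-\eta})$. \qed

\section{Counting $A_4$-quartics}\label{sec:count}

Let $\psi\neq1$ have conductor $f=f(\psi)$. The quartic algebra attached to $\xi\in H^1(\Q,V_\psi)$ has discriminant $(fn(\xi))^2$. The odd part of $n(\xi)$ is the product of the odd primes at which $\xi$ is ramified. Its $2$-part $n_2$ is given by the following table, which is read off from the conductor--discriminant formula, the Hilbert symbol and \eqref{eq:quad}.
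\[\begin{array}{l|cccc|cc}
&\multicolumn{4}{c|}{\psi_2=1}&\multicolumn{2}{c}{\psi_2\ne1}\\
n_2&1&4&8&16&1&8\\\hline
\text{number of local classes}&4&12&24&24&1&3\\
\text{sum of }\epsilon&-4&12&0&0&-1&3
\end{array}\]
Let $a(\psi,n)$ be the number of $\xi\ne0$ with $n(\xi)=n$. Each field arises from two characters $\psi$, and from three classes $\xi$ for each. So, with $Y=X^{1/2}$,
\begin{equation}\label{eq:six}
6N(X)=\sum_{f(\psi)n\le Y}a(\psi,n).
\end{equation}

\subsection{Summing over the cubic resolvent}
Put
\[\fc=\tfrac{11}9\fc_{\{2,3\}}=\frac{11}{27}\prod_{p>3}\Big(1-\frac1p\Big)\Big(1+\frac{\kappa_p}p\Big),\]
and define
\begin{equation}\label{eq:Z}
\begin{aligned}
Z_+(s)&=\fc\Big(1+\frac1{4^s}+\frac4{8^s}+\frac2{16^s}\Big)\Big(1+\frac9{11\cdot3^s}\Big)\prod_{p>3}\Big(1+\frac{p^{1-s}}{p+\kappa_p}\Big),\\
Z_-(s)&=\fc\Big(1-\frac1{4^s}-\frac2{8^s}\Big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:smalln}
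Write $Z_+(s)-\frac12Z_-(s)=\sum b(n)n^{-s}$. Then
\[\sum_{f(\psi)\le T}a(\psi,n)=b(n)T+O(n^CT^{1-\eta}).\]
\end{lemma}
\begin{proof}
Let $S$ be the set of primes dividing $6n$. Apply \eqref{eq:E} with $T/\prod_{p\in S}f(\psi_p)$ in place of $T$, and sum over the $\psi_p$. Both main terms are products of local factors. At $p$, the generating series of the factor of $\hat\varphi(0)$ is
\[\frac13\sum_{\psi_p}\frac1{f(\psi_p)|H^0|}\sum_{\xi_p}n(\xi_p)^{-s}.\]
This equals $1+\kappa_p/p+p^{-s}$ for $p>3$, and $11/9+3^{-s}$ for $p=3$. By the table it is $1+4^{-s}+4\cdot8^{-s}+2\cdot16^{-s}$ for $p=2$. The factor at infinity is $1$. This gives $Z_+$.

Now insert $\epsilon$. For odd $p$ the sign is $1$ on unramified classes, and its sum over the ramified classes is $0$. So the terms $p^{-s}$ disappear. The factor at $2$ becomes $-1+4^{-s}+2\cdot8^{-s}$, and the factor at infinity becomes $(-1+3)/4$. This gives $-\frac12Z_-$.
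\end{proof}

The function $Z_+(s)$ is $\zeta(s)$ times a product which converges absolutely for $\re s>1/2$. Its residue at $s=1$ is $12c_1$. Let $\gamma_2$ be the constant term of its Laurent series there. Since $Z_-(1)=\fc/2$, we have
\begin{equation}\label{eq:b}
\begin{gathered}
\sum_{n\le M}b(n)=12c_1M+O(M^{1-\eta}),\\
\sum_{n\le M}\frac{b(n)}n=12c_1\log M+\gamma_2-\frac\fc4+O(M^{-\eta}).
\end{gathered}
\end{equation}

\subsection{Fixing the cubic resolvent}
Let $p$ be odd with $\psi_p=1$. The Fourier transform of the indicator function of the ramified classes is supported on the unramified classes. There it equals the trace of Frobenius in the corresponding $3$-dimensional representation $\rho_\xi$. So \eqref{eq:poisson} gives a form of the formula of Cohen and Thorne \cite{CT16}:
\begin{equation}\label{eq:CT}
\begin{gathered}
1+\sum_n\frac{a(\psi,n)}{n^s}=\sum_\xi D_{\psi,\xi}(s),\\
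D_{\psi,\xi}(s)=P_{\xi}(2^{-s})\prod_{p>2,\ \psi_p=1}\Big(1+\frac{\operatorname{tr}\rho_\xi(\mathrm{Frob}_p)}{p^s}\Big).
\end{gathered}
\end{equation}
Here $\xi$ runs over the classes which are unramified at odd primes and trivial at infinity. The polynomials $P_\xi$ lie in a fixed finite set. We have $P_0(u)=1+3u^2+6u^3+6u^4$ if $\psi_2=1$, and $P_0(u)=1+3u^3$ otherwise. Let $r_\psi$ be the residue of $D_{\psi,0}$ at $s=1$.

\begin{lemma}\label{lem:largen}
For $T,M\ge1$ we have
\[\sum_{f(\psi)\le T}\ \sup_{M'\le M}\Big|\sum_{n\le M'}a(\psi,n)-r_\psi M'\Big|\ll T^{1+\eps}M^{1-\eta}.\]
\end{lemma}
\begin{proof}
By Proposition \ref{prop:upper}(1) there are $O(T^{1+\eps})$ pairs $(\psi,\xi)$ in \eqref{eq:CT}. Each $D_{\psi,\xi}$ has coefficients $O(n^\eps)$. It is the Artin $L$-function $L(s,\rho_\xi)$, of conductor $O(T^2)$, times a function which is holomorphic and $O(T^\eps)$ for $\re s\ge3/4$. For $\xi=0$ the $L$-function is $\zeta(s)L(s,\psi)L(s,\bar\psi)$, so $r_\psi\ll T^\eps$. For $\xi\ne0$ the representation is irreducible and induced from a cyclic cubic field, so it comes from a cusp form on $\GL_3$ \cite{AC89}. Each $L$-function arises from $O(1)$ pairs.

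If $T\le M^c$ for a small absolute $c>0$, then Perron's formula and the convexity bound give the result. So suppose that $T>M^c$.

We use the zero density theorem of Kowalski and Michel \cite[Thm.~2]{KM02}. Consider at most $T^C$ cuspidal representations of $\GL_1$ or $\GL_3$ over $\Q$, with conductors at most $T^C$ and a common archimedean component, which satisfy the Ramanujan conjecture. Then for $0<\kappa\le1/4$ and $t\geq2$, their $L$-functions have in total $O(t^CT^{C\kappa})$ zeros with $\re s\ge1-\kappa$ and $|\operatorname{Im}s|\le t$.

Fix a small $\kappa$. For all but $O(T^{1/2})$ of our pairs, the functions $L(s,\psi)$ and, when $\xi\neq0$, $L(s,\rho_\xi)$ have no zeros with $\re s\ge1-\kappa$ and $|\operatorname{Im}s|\le T^\kappa$. By the Borel--Carath\'eodory and three circles theorems, they are then $O(T^\eps)$ for $\re s\ge1-\kappa/2$ and $|\operatorname{Im}s|\le T^\kappa/2$. For these pairs we apply Perron's formula at height $t=\frac12\min(T^\kappa,M^{\kappa/4})$. The error is
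\[\ll(TM)^\eps(M/t+tM^{1-\kappa/2})\ll T^\eps M^{1-\eta}.\]
The remaining pairs contribute $O(T^{1/2+\eps}M^{1+\eps})$, which suffices as $T>M^c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Sum $a(\psi,n)$ over $f\le T$ and $n\le M$, where $M$ is a small power of $T$. Evaluate the sum once by Lemma \ref{lem:smalln} and \eqref{eq:b}, and once by Lemma \ref{lem:largen}. This gives $\sum_{f\le T}r_\psi=12c_1T+O(T^{1-\eta})$. So there is a constant $\gamma_1$ with
\[\sum_{f(\psi)\le T}\frac{r_\psi}{f(\psi)}=12c_1\log T+\gamma_1+O(T^{-\eta}).\]

Now let $M$ be a small power of $Y$, and split \eqref{eq:six} at $n=M$. Use Lemma \ref{lem:smalln} for $n\le M$. For $n>M$ use Lemma \ref{lem:largen} on dyadic ranges of $f$. We obtain
\begin{align*}
6N(X)&=Y\sum_{n\le M}\frac{b(n)}n+\sum_{f(\psi)\le Y/M}r_\psi\Big(\frac Y{f(\psi)}-M\Big)+O(M^CY^{1-\eta}+Y^{1+\eps}M^{-\eta})\\
&=Y\Big(12c_1\log Y+\gamma_1+\gamma_2-12c_1-\frac\fc4\Big)+O(Y^{1-\eta}).
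\end{align*}
This is Theorem \ref{thm:main}, with
\begin{equation}\label{eq:c0}
c_0=\frac{\gamma_1+\gamma_2}6-2c_1-\frac\fc{24}.
\end{equation}
\qed

\section{Interpretation via stacks}\label{sec:stacks}

The algebras $\cD_\rho$ define a Brauer class on $BA_4$. In the language of \cite{LS24}, it is unramified along the sectors of $3$-cycles and ramified along the sector of double transpositions. The series $Z_+$ and $Z_-$ are the contributions of the trivial class and of this class. Only $Z_+$ has a pole at $s=1$, so $c_1$ is a single Euler product. The Brauer class accounts for the term $-\fc/24$ in \eqref{eq:c0}. For the height $fn^2$ both series are evaluated at $s=2$, and both contribute to the leading constant.

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Fix the signature in the proof of Lemma \ref{lem:smalln}. The two archimedean factors $(1,\frac12)$ become $(\frac14,-\frac14)$ for totally real fields, and $(\frac34,\frac34)$ for complex fields. So $\sum b(n)n^{-s}$ becomes $\frac14(Z_++Z_-)$ or $\frac34(Z_+-Z_-)$. Apply the lemma with $T=X/n^2$ for each $n\le M$. By Lemma \ref{lem:largen}, the fields with $n>M$ contribute $O(X^{1+\eps}/M)$. Taking $M$ to be a small power of $X$ and dividing by $6$ gives the stated formulae. Finally,
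\begin{align*}
\frac{Z_+(2)}{12}&=\frac{145}{3456}\prod_{p>3}\Big(1-\frac1p\Big)\Big(1+\frac{\kappa_p}p+\frac1{p^2}\Big),\\
\frac{Z_-(2)}{12}&=\frac{319}{10368}\prod_{p>3}\Big(1-\frac1p\Big)\Big(1+\frac{\kappa_p}p\Big).
\end{align*}
These are the constants of \cite[Conj.~1.2]{LS24}, where each field is counted twice.
\end{proof}

\end{document}
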